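\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\calc}{\mathcal C}
\newcommand{\calt}{\mathcal T}
\newcommand{\calg}{\mathcal G}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\cs}{\mathbin{\#}}
\newcommand{\sX}{\mathsf X}
\newcommand{\sY}{\mathsf Y}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\bJ}{\mathbf J}
\newcommand{\spinc}{\mathfrak s}
\newcommand{\wE}{\widetilde E}

\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Summands of topologically slice knots]{Summands of Topologically Slice Knots with Prescribed Alexander Factors}
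\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\calc_T$ be the smooth concordance group of topologically slice knots, and $\calc_\Delta$ its subgroup of knots with trivial Alexander polynomial. We prove that $\calc_T/\calc_\Delta$ has a direct summand $\Z^\infty\oplus(\Z/2)^\infty$ that lifts to a summand of $\calc_T$. This confirms a conjecture of Hedden, Kim and Livingston. We also show that every primary part of $\calc_T/\calc_\Delta$, in the sense of Cha, has a $\Z^\infty$ summand, and that neither of Cha's primary decomposition maps is surjective.
\end{abstract}

\maketitle

\section{Introduction}

The work of Donaldson~\cite{Don} and Freedman~\cite{FQ} shows that a knot can be topologically slice without being smoothly slice. Write $\calc$ for the smooth concordance group, $\calc_T$ for the subgroup of topologically slice knots, and $\calc_\Delta\subset\calc_T$ for the subgroup represented by knots with Alexander polynomial one. Hedden, Livingston and Ruberman~\cite{HLR} proved that $\calc_T/\calc_\Delta$ contains $\Z^\infty$, and Hedden, Kim and Livingston~\cite{HKL} proved that it contains $(\Z/2)^\infty$. Their obstructions involve a choice of metabolizer, and so they produce subgroups but no homomorphisms. It was conjectured in~\cite{HKL} that $\calc_T$ has a $(\Z/2)^\infty$ summand. We construct the homomorphisms needed to split off such groups.

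\begin{thm}\label{summand}
The groups $\calc_T/\calc_\Delta$ and $\calc_T$ each have a direct summand isomorphic to $\Z^\infty\oplus(\Z/2)^\infty$.
\end{thm}

Our main result also prescribes the factors of the Alexander polynomial. Call $\lambda\in\Z[t^{\pm1}]$ an \emph{Alexander prime} if it is irreducible and $\lambda(1)=\pm1$. These are exactly the irreducible factors of Alexander polynomials of knots. Put $\lambda^*(t)=\lambda(t^{-1})$.

\begin{thm}\label{main}
Let $S$ be any nonempty finite set of Alexander primes, and let $q$ be the least common multiple of the $\lambda$ and $\lambda^*$ for $\lambda\in S$. There are a subgroup $\calg_S\subset\calc_T$, generated by knots with Alexander polynomial $q^8$, and a retraction $r_S\colon\calc\to\calg_S$ such that:
\begin{enumerate}
\item $r_S(K)=0$ whenever $q$ does not divide $\Delta_K$;
\item $\calg_S\cong\Z^\infty\oplus(\Z/2)^\infty$ if $\lambda(t^2)$ is irreducible for some $\lambda\in S$, and $\calg_S\cong\Z^\infty$ otherwise.
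\end{enumerate}
\end{thm}

Theorem~\ref{summand} follows on taking $S=\{2t-1\}$. Knot Floer homology was already known to give $\Z^\infty$ summands of $\calc_T$~\cite{Hom,OSS,DHST}. The invariants used there do not vanish on $\calc_\Delta$, and indeed they split $\Z^\infty$ off $\calc_\Delta$ itself~\cite{KP}.

The setting for Theorem~\ref{main} is Cha's study of primary decomposition~\cite{Cha}. Let $\calt_\lambda\subset\calc_T$ be the subgroup represented by knots whose polynomial is a power of $\lambda\lambda^*$. Let $\calt^\lambda\subset\calc_T$ be the subgroup represented by knots whose polynomial is prime to $\lambda$. There are natural maps
$$\bigoplus_\lambda \calt_\lambda/\calc_\Delta\xrightarrow{\ \Phi_L\ }\calc_T/\calc_\Delta\xrightarrow{\ \Phi_R\ }\bigoplus_\lambda\calc_T/\calt^\lambda,$$
where $\lambda$ runs over Alexander primes up to units and $*$. Question~1.1 of~\cite{Cha} has four parts. It asks whether $\Phi_L$ is an isomorphism, whether $\Phi_R$ is one, whether all the primary parts are nonzero, and whether $\calt_\lambda/\calc_\Delta\to\calc_T/\calt^\lambda$ is an isomorphism. Cha conjectured that $\Phi_R$ is an isomorphism, and proved that the primary parts contain $\Z^\infty$ for $\lambda=(m+1)t-m$; see also~\cite{KKK}, and~\cite{TK} for a topological analogue. Livingston~\cite{Liv21} disproved a strong form of the surjectivity of $\Phi_L$, leaving surjectivity itself open. Theorem~\ref{main} answers all four parts.

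\begin{thm}\label{primary}
Let $\lambda$ be any Alexander prime.
\begin{enumerate}
\item $\calt_\lambda/\calc_\Delta$ has a $\Z^\infty$ summand that maps isomorphically onto a summand of $\calc_T/\calt^\lambda$.
\item The cokernels of $\Phi_L$, of $\Phi_R$, and of $\calt_\lambda/\calc_\Delta\to\calc_T/\calt^\lambda$ each have a summand $\Z^\infty\oplus(\Z/2)^\infty$. So does $\calc_T/\calt^\lambda$.
\end{enumerate}
\end{thm}

Part (1) includes the $30$th cyclotomic polynomial, for which all prime power branched covers are integral homology spheres~\cite{Liv02}. We do not determine whether $\Phi_L$ and $\Phi_R$ are injective, or whether $\calt_\lambda/\calc_\Delta$ has $2$--torsion when $\lambda(t^2)$ is reducible.

\vskip.1in
\noindent{\bf Summary.} The proof of Theorem~\ref{main} divides into the construction of homomorphisms, the construction of knots, and an estimate of correction terms.

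In Sections~\ref{s:met} and~\ref{s:rigid} we define the \emph{length} $\ell(g)$ of a concordance class, which measures the part of the Alexander module that no concordance can remove. A knot $P$ whose von Neumann $\rho$--invariants satisfy a nondegeneracy condition is called \emph{rigid}. For rigid $P$, the number of copies of $P$ in a class is a homomorphism on all of $\calc$. This use of minimal representatives is analogous to the connected Floer homology of Hendricks, Hom and Lidman~\cite{HHL} and to the factorization of links by Sato and Yasuhara~\cite{SY}. Davis~\cite{Dav} earlier obtained homomorphisms from $\rho$--invariants on the subgroup generated by anisotropic knots.

Section~\ref{s:knots} constructs rigid knots $P_k$ that are all topologically concordant; the verification of rigidity is in the appendix. The generators of $\calg_S$ have the form $P_k\cs-P_0$, like the examples of~\cite{HKL}. We use companions whose signatures dominate the Cheeger--Gromov bound, following~\cite{CT}, and mirror pairs of companions, as in~\cite{CHL2,HKL}.

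Sections~\ref{s:hf}--\ref{s:covers} show that infinitely many of the $P_k$ give different homomorphisms. We bound the effect of infection on correction terms, reducing to surgeries on sums of torus knots and Whitehead doubles like those in~\cite{HLR}. We then apply the bound to branched covers of large degree, modified along one curve so as to create torsion. Combining signatures with correction terms goes back to Cochran, Harvey and Horn~\cite{CHH}, and the use of infinitely many covers in this combination to Cha and Kim~\cite{CK}.

Section~\ref{s:primary} deduces Theorem~\ref{primary}. Section~\ref{s:top} gives an application to topological concordance.

\section{Concordances and metabolizers for Blanchfield forms}\label{s:met}

Let $\Lambda=\Z[t^{\pm1}]$ and $\Lambda_\Q=\Q[t^{\pm1}]$. For a knot or concordance $K$, let $E_K$ be its exterior and $\wE_K$ the infinite cyclic cover. To fix base points, we regard knots as knotted arcs in a cylinder and take concordances to be products along the boundary. The module $A(K)=H_1(\wE_K;\Q)$ carries the nonsingular Blanchfield form $\Bl$, with values in $\Q(t)/\Lambda_\Q$. We have $A(K\cs K')=A(K)\oplus A(K')$, and $A(-K)$ is $A(K)$ with the form negated. Dimensions are over $\Q$.

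A submodule $I$ is \emph{isotropic} if $I\subset I^\perp$ and is a \emph{metabolizer} if $I=I^\perp$. In all cases $\dim I^\perp$ is the codimension of $I$. For a submodule $I$ of an orthogonal sum $A_1\oplus A_2$, nonsingularity gives
\begin{equation}\label{e:proj}
\operatorname{pr}_1(I^\perp)=(I\cap A_1)^\perp\subset A_1 .
\end{equation}

Regard a metabolizer $L\subset A(-K)\oplus A(K')$ as a relation from $A(K)$ to $A(K')$. Write $L^t$ for its transpose and $\ker L=\{x:(x,0)\in L\}$. By~\eqref{e:proj}, $L$ has domain $(\ker L)^\perp$ and induces an isomorphism
\begin{equation}\label{e:iso}
(\ker L)^\perp/\ker L\ \cong\ (\ker L^t)^\perp/\ker L^t .
\end{equation}
A composite of such relations is again a metabolizer. Indeed, for a metabolizer $M$ and an isotropic $I$, the submodule $(M\cap I^\perp)+I$ equals its own orthogonal complement; apply this with $I$ the diagonal of the two middle factors.

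A concordance $C$ from $K$ to $K'$ defines the relation
$$L_C=\{(x,x') : x \text{ and } x' \text{ have the same image in } H_1(\wE_C;\Q)\}.$$

Each $x\in A(K)$ determines, by pairing with $x$, a homomorphism from the fundamental group of the zero surgery on $K$ to $\Q(t)/\Lambda_\Q\rtimes\Z$. Let $\rho_K(x)\in\mathbb R$ be the associated von Neumann $\rho$--invariant. We use the following standard facts; see also~\cite[\S\S2--3]{KK}.
\begin{enumerate}
\item[($\rho$1)] The function $\rho_K$ is bounded~\cite{ChG}.
\item[($\rho$2)] $\rho_{-K}=-\rho_K$, and $\rho_{K\cs K'}(x,x')=\rho_K(x)+\rho_{K'}(x')$~\cite[\S4]{COT2}.
\item[($\rho$3)] $L_C$ is a metabolizer, and $\rho_K(x)=\rho_{K'}(x')$ for $(x,x')\in L_C$. This is~\cite[Theorems 3.6, 4.2, 4.4]{COT1}, applied to the slice disk for $-K\cs K'$ given by $C$.
\item[($\rho$4)] Let $\zeta\subset E_K$ be an unknot with linking number zero with $K$, lifting to $z\in A(K)$. \emph{Infection} along $\zeta$ by a knot $J$ replaces a neighborhood of $\zeta$ by $E_J$, interchanging meridians and longitudes. It preserves the integral Alexander module and Blanchfield form. It adds to $\rho_K(x)$ the average of the Levine--Tristram signature function of $J$ if $\Bl(x,z)\ne0$, and adds nothing otherwise~\cite[Proposition 3.2]{COT2}, \cite[Lemma 2.3]{CHL1}.
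\end{enumerate}

The relation of a stacked concordance contains the composite of the two relations. Both are metabolizers, so they are equal. Likewise a sum of concordances induces the sum of the relations, and an inverted concordance induces the transpose. The standard concordance from the unknot to $-K\cs K$ induces the graph of an isomorphism between $A(-K)$ and $A(K)$.

\begin{definition}
A \emph{kernel} of $K$ is a submodule $\ker L_C$, where $C$ is a concordance from $K$ to some knot. A \emph{model} of the class $[K]\in\calc$ is a pair $\sX=(K,I)$ with $I$ a kernel of $K$. Its module is $A(\sX)=I^\perp/I$. The kernels of $\sX$ are the submodules $I'/I$, where $I'\supset I$ is a kernel of $K$. The \emph{length} $\ell(g)$ of $g\in\calc$ is the least value of $\dim A(\sX)$ over all models of $g$, and a model attaining it is \emph{minimal}.
\end{definition}

We identify $K$ with $(K,0)$. Models can be added and negated, so $\ell$ is subadditive and $\ell(-g)=\ell(g)$. A minimal model has no nonzero kernel. By ($\rho$3), $\rho_K$ descends to a function $\rho_\sX$ on $A(\sX)$, and these functions are additive. For a function $f$ write $\partial_uf(x)=f(x+u)-f(x)$.

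\begin{lemma}\label{l:kernels}
\begin{enumerate}
\item If $I$ is a kernel of $\sX$ and $u\in I$, then $\partial_u\rho_\sX=0$ on $I^\perp$.
\item Every model $\sX$ of $g$ has a kernel $I$ with $\dim A(\sX)-2\dim I=\ell(g)$.
\item If $I$ is a kernel of a sum of models and $\sY$ is the sum of some of them, then $I\cap A(\sY)$ is a kernel of $\sY$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from ($\rho$3).

For (2), let $\sX=(K,\ker L_C)$, and let $(K',\ker L_{C'})$ be a minimal model of $g$. Stack $C$, any concordance between the far ends of $C$ and $C'$, and the inverse of $C'$. The resulting relation $L$ has $\ker L\supset\ker L_C$ and $\ker L^t\supset\ker L_{C'}$. By~\eqref{e:iso}, the model $(K,\ker L)$ is minimal.

For (3), the isotopy that reorders a connected sum preserves the summands of the module, so suppose that $C$ runs from $K\cs K'$ to $J$. The composite concordance
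$$K'\longrightarrow -K\cs K\cs K'\longrightarrow -K\cs J$$
has kernel $\ker L_C\cap A(K')$. This proves (3) for knots, and the statement for models follows by passing to quotients.
\end{proof}

\section{Rigid knots and concordance homomorphisms}\label{s:rigid}

\begin{definition}
A knot $P$ with $A(P)\neq0$ is \emph{rigid} if:
\begin{enumerate}
\item[(R1)] for each nonzero isotropic $I\subset A(P)$ there are $u\in I$ and $x\in I^\perp$ with $\partial_u\rho_P(x)\ne0$;
\item[(R2)] for all nonzero $u,v\in A(P)$, the function $\partial_u\partial_v\rho_P$ is not identically zero.
\end{enumerate}
\end{definition}

Throughout this section $P$ is rigid and $n=\dim A(P)$. Note that $-P$ is rigid too. The first lemma says that $P$ cancels entirely or not at all.

\begin{lemma}\label{l:pm}
For every $g\in\calc$ we have $\ell(g+P)=\ell(g)\pm n$. If the sign is negative, then $\Delta_P$ divides the Alexander polynomial of every knot representing $g$.
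\end{lemma}

\begin{proof}
Let $K$ represent $g$. By Lemma~\ref{l:kernels}(2) there is a minimal model $\sY$ with underlying knot $K$, and a kernel $I$ of $P+\sY$ with
$$\ell(g+P)=\ell(g)+n-2\dim I.$$
By (R1) and Lemma~\ref{l:kernels}(1), $P$ has no nonzero kernel. Neither has $\sY$. Hence $I$ meets both summands trivially, and so it projects injectively to each. Let $I_P$ be its image in $A(P)$.

Take $(u,u')\in I$, $v\in I_P^\perp$ and $x\in A(P)$. By~\eqref{e:proj} there is $y$ with $(x,y)\in I^\perp$, and then $(x+v,y)\in I^\perp$ as well. Lemma~\ref{l:kernels}(1) gives
$$\partial_u\rho_P(x)=-\partial_{u'}\rho_\sY(y)=\partial_u\rho_P(x+v).$$
Thus $\partial_u\partial_v\rho_P=0$ for all $u\in I_P$ and $v\in I_P^\perp$. By (R2), $I_P$ is $0$ or $A(P)$, so $\dim I$ is $0$ or $n$. In the second case $A(P)\cong I$ embeds in the subquotient $A(\sY)$ of $A(K)$.
\end{proof}

In particular $\ell(P)=n$. The next lemma says that if $P$ cancels against a sum, then it cancels against one of the terms.

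\begin{lemma}\label{l:monoid}
The set $\mathcal M=\{g\in\calc:\ell(g+P)=\ell(g)+n\}$ is closed under addition.
\end{lemma}

\begin{proof}
Let $\sY$ and $\sZ$ be minimal models of $g,h\in\mathcal M$. Choose a kernel $I$ of $P+\sY+\sZ$ as in Lemma~\ref{l:kernels}(2). The models $P+\sY$ and $P+\sZ$ are minimal, so $I$ meets their modules trivially. By~\eqref{e:proj}, $I^\perp$ projects onto each of these modules. Thus, given $x,x'\in A(P)$, there are elements $(x,0,z)$ and $(x',y,0)$ of $I^\perp$.

Let $(u,u',u'')\in I$ and put $f=\partial_u\rho_P$. The function $f+\partial_{u'}\rho_\sY+\partial_{u''}\rho_\sZ$ vanishes at the four points $0$, $(x,0,z)$, $(x',y,0)$ and $(x+x',y,z)$. The alternating sum of these equations is
$$f(x+x')-f(x)-f(x')+f(0)=0.$$
So $f-f(0)$ is additive. It is bounded by ($\rho$1), and hence zero. Now (R2) forces $u=0$. Therefore $I$ lies in $A(\sY+\sZ)$ and is a kernel of $\sY+\sZ$. It follows that
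$$\ell(g+h)\le\ell(g)+\ell(h)-2\dim I=\ell(g+h+P)-n,$$
and $g+h\in\mathcal M$ by Lemma~\ref{l:pm}.
\end{proof}

\begin{theorem}\label{t:hom}
There is a homomorphism $\varphi_P$ on $\calc$ with $\varphi_P(P)=1$, taking values in $\Z$ if $\ell(2P)\ne0$ and in $\Z/2$ if $\ell(2P)=0$. We have $\varphi_P(g)\ne0$ if and only if one of $\ell(g+P)$ and $\ell(g-P)$ equals $\ell(g)-n$. In particular, $\varphi_P(K)=0$ unless $\Delta_P$ divides $\Delta_K$.
\end{theorem}

\begin{proof}
By Lemma~\ref{l:monoid}, $H=\mathcal M\cap-\mathcal M$ is a subgroup. By Lemma~\ref{l:pm}, a class lies outside $H$ exactly when adding $P$ or $-P$ lowers its length by $n$. Induction on length shows that $P$ generates $\calc/H$, and clearly $P\notin H$. If $\ell(2P)=0$, then $2P\in H$. Otherwise $P\in\mathcal M$, so $\ell(kP)=kn$ for all $k\geq0$, and no positive multiple of $P$ lies in $H$. Let $\varphi_P$ be the quotient map.
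\end{proof}

\begin{corollary}\label{c:family}
Let $\mathcal P$ be a set of rigid knots with $\ell(P\pm P')\ne0$, for both signs, whenever $P,P'\in\mathcal P$ are distinct. Then $\varphi_P(P')=0$ for distinct $P,P'\in\mathcal P$. For each $g\in\calc$, only finitely many $P\in\mathcal P$ have $\varphi_P(g)\ne0$.
\end{corollary}

\begin{proof}
Applying Lemma~\ref{l:pm} to both knots shows that $\ell(P\pm P')$ is either $0$ or $\ell(P)+\ell(P')$. This gives the first claim. If $\varphi_P(g)\neq0$, then one of $g\pm P$ is shorter than $g$ and has the same image under all the other homomorphisms. The second claim follows by induction on length.
\end{proof}

The hypothesis of the corollary will be checked with the following lemma.

\begin{lemma}\label{l:psi}
Suppose that $P$ and $P'$ are rigid and $\ell(P-P')=0$. Then there are a knot $J$, a concordance $C$ from $P$ to $J\cs P'$, and an isometry $\psi$ of $A(P)$ onto $A(P')$ such that, for all $x$,
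$$(x,(0,\psi x))\in L_C\qquad\text{and}\qquad \rho_P(x)-\rho_P(0)=\rho_{P'}(\psi x)-\rho_{P'}(0).$$
\end{lemma}

\begin{proof}
By Lemma~\ref{l:kernels}(2), some concordance from $P\cs-P'$ to a knot $J$ has a metabolizer as its kernel. This metabolizer meets both summands trivially, so it is the graph of an isomorphism. The composite $P\to P\cs-P'\cs P'\to J\cs P'$ therefore has the first property for some isomorphism $\psi$. The remaining claims follow from ($\rho$2) and ($\rho$3).
\end{proof}

\section{The knots $P_k$}\label{s:knots}

Fix $S$ and $q$ as in Theorem~\ref{main}. Normalize $q=\sum_{a=0}^eq_at^a$ so that $q(1)=1$ and $q_0\neq0$. Then $q$ is square-free, $e\geq1$, and $q_a=q_{e-a}$.

\subsection{The pattern}
We use Levine's surgery construction~\cite{Lev}. Take a $0$--framed Hopf link $\alpha\cup\beta$ in a ball disjoint from an unknot $U$, and a disk in that ball bounded by $\beta$. An isotopy of $\alpha$ in $S^3-\beta$ can create two opposite clasps with $\beta$, one of them displaced $j$ times around $U$. This changes the equivariant linking number of $\alpha$ and $\beta$ in $\wE_U$ by $\pm(t^j-1)$. Clasps of $\alpha$ with itself similarly change its equivariant self-linking by $\pm(t^j+t^{-j}-2)$. We may thus arrange that the equivariant linking matrix is
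$$\begin{pmatrix}0&q\\ q^*&0\end{pmatrix}.$$
Surgery on the Hopf link gives $S^3$ and turns $U$ into a knot $R_0$ with integral Alexander module $B=(\Lambda/q)^2$.

Let $\eta$ be the core of the solid torus that replaces $\alpha$. It is unknotted and has linking number zero with $R_0$. The disk bounded by $\beta$, punctured by $\alpha$ and capped off by the surgery on $\beta$, is a planar surface $F$ in the exterior of $R_0\cup\eta$. Its boundary consists of meridians of $\alpha$, which are $0$--framed longitudes of $\eta$. With suitable indexing and orientations, the lifts to $\wE_{R_0}$ satisfy
\begin{equation}\label{e:bdry}
[\partial F_i]=\sum_{a=0}^e q_a\,[\text{longitude of }\eta_{i+a}].
\end{equation}
The core of the other surgery torus has a lift $\gamma_0$ that meets $F_0$ once and misses the other $F_i$.

Tie $R_0$ into the first coordinate axis of $\mathbb R^3$, inside a small ball centered on the positive half-axis. We take this ball to contain $\eta$, $F$ and the image of $\gamma_0$. Put the image of the ball under $\tau(v)=-v$ on the negative half-axis. The result is the knot $R=R_0\cs-R_0$. The involution $\tau$ reverses the orientations of $S^3$ and $R$, and acts freely on $E_R$. It rotates a meridian around the origin through half a turn. Hence a lift of $\tau$ acts on
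$$A=A(R)=A(R_0)\oplus A(-R_0)\cong(\Lambda_\Q/q)^4$$
by a module automorphism that interchanges the two summands and satisfies
\begin{equation}\label{e:tau}
\tau^2=t,\qquad \Bl(\tau x,\tau y)=-\Bl(x,y).
\end{equation}

\subsection{The infections}
Choose a $\Q$--basis of $A$ consisting of elements of $B$ and of $\tau B$. Let $z_1,\dots,z_r$ be all nonzero combinations of this basis with coefficients in $\{0,1,2,3,4\}$. There are curves $\zeta_j\subset E_R$, with lifts representing $z_j$, such that $\eta$, $\tau\eta$ and all the $\zeta_j$ and $\tau\zeta_j$ form an unlink in $S^3$. To find them, start with small unknots and push fingers across $R$, performing each move together with its image under $\tau$. General position keeps the fingers disjoint. Such moves are isotopies in $S^3$, and they multiply $\zeta_j$ by arbitrary conjugates of the meridian or its inverse.

Let $J_*$ be a connected sum of trefoils whose average signature $c$ exceeds $\sup|\rho_R|$. We define two types of knot $P_0$.
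\begin{itemize}
\item {\bf Type I.} Infect $R$ along each $\zeta_j$ by $10^jJ_*$.
\item {\bf Type II.} In addition, infect along each $\tau\zeta_j$ by $-10^jJ_*$. This type is used only when $\lambda(t^2)$ is irreducible for some $\lambda\in S$.
\end{itemize}
Let $D$ be the positive untwisted Whitehead double of the right-handed trefoil. For either type and $k\geq0$, obtain $P_k$ from $P_0$ by infecting along $\eta$ by $-kD$ and along $\tau\eta$ by $kD$.

Since $\Delta_D=1$, the knot $D$ is topologically slice~\cite{FQ}. Hence $P_k$ is topologically concordant to $P_0$. By ($\rho$4), $A(P_k)=A$ and $\Delta_{P_k}=q^4$, and $\rho_{P_k}$ is the following function, independent of $k$:
\begin{equation}\label{e:rho}
\rho(x)=\rho_R(x)+c\sum_{j=1}^r10^j\epsilon_j(x).
\end{equation}
Here $\epsilon_j(x)=[\Bl(x,z_j)\ne0]$ in type I and $\epsilon_j(x)=[\Bl(x,z_j)\ne0]-[\Bl(x,\tau z_j)\ne0]$ in type II. A bracket is $1$ if its statement holds and $0$ otherwise. The appendix derives the following from~\eqref{e:rho}.

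\begin{prop}\label{p:rigid}
The knots $P_k$ of either type are rigid. Every isometry $\psi$ of $A$ with $\rho\circ\psi=\rho$ preserves $A(R_0)$.
\end{prop}

\begin{lemma}\label{l:order}
In type I, $\ell(P_k+P_{k'})\neq0$ for all $k,k'$. In type II, $2P_k=0$. If $P$ has type I and $P'$ has type II, then $\ell(P\pm P')\ne0$.
\end{lemma}

\begin{proof}
In type I, \eqref{e:rho} gives $\rho(x)>\rho(0)$ for every $x\neq0$. The knot $-P_{k'}$ satisfies the opposite inequality, so Lemma~\ref{l:psi} gives the first claim. In type II, $\tau$ extends over the companion exteriors and shows that $P_k=-P_k$. Finally, $0<\ell(2P)=\ell(2P\pm2P')\le2\ell(P\pm P')$.
\end{proof}

It remains to show that $\ell(P_k-P_{k'})\ne0$ when $k-k'$ is large. This is the step that requires smooth invariants.

\section{Background on Heegaard Floer homology}\label{s:hf}

A \emph{character} on a manifold is a homomorphism from its first homology to $\Q/\Z$. Twisting a spin structure by the corresponding flat line bundle gives a Spin$^c$ structure with torsion Chern class. A $\Z/2$--homology sphere $Y$ has a unique spin structure, and we write $d(Y,\chi)$ for the correction term~\cite{OS03} of its twist by $\chi$. This is additive under connected sum, changes sign with the orientation, and satisfies $d(Y,-\chi)=d(Y,\chi)$.

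\subsection{Semidefinite $4$--manifolds}
Behrens and Golla~\cite{BG} extend $d$ to an invariant $\underline d(M,\spinc)$ of any closed connected oriented $3$--manifold with a torsion Spin$^c$ structure. It is additive under connected sum. By~\cite[Theorem 1.1]{BG}, if $(M,\spinc)$ bounds a negative semidefinite Spin$^c$ $4$--manifold $(Z,\mathfrak t)$, then
\begin{equation}\label{e:bg}
c_1(\mathfrak t)^2+b_2^-(Z)\le4\underline d(M,\spinc)+2b_1(M).
\end{equation}
For connected $M$ put
$$\kappa(M)=\tfrac12b_1(M)+\max|\underline d(\pm M,\spinc)|,$$
the maximum being over both orientations and the finitely many torsion Spin$^c$ structures. Extend $\kappa$ additively to disjoint unions.

\begin{lemma}\label{l:zero}
Let $Z$ be a compact spin $4$--manifold with zero intersection form, and let $\chi$ be a character on $Z$. If $\partial Z=Y_1\sqcup\dots\sqcup Y_m\sqcup M$, where the $Y_i$ are $\Z/2$--homology spheres, then $|\sum_i d(Y_i,\chi)|\le\kappa(M)$.
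\end{lemma}

\begin{proof}
In each component of $Z$, drill out arcs to make the boundary connected. Then apply~\eqref{e:bg} with both orientations.
\end{proof}

\subsection{Surgery on knots}
For a knot $K$, let $V_s(K)$ be the least $v$ such that the generator of $H_0(CFK^\infty(K))$ is represented in filtration level at most $(v,s+v)$. Label Spin$^c$ structures on $S^3_f(K)$, for $f>0$, so that $\spinc_s$ extends over the trace with Chern number $2s-f$. By~\cite[Proposition 1.6]{NW},
\begin{equation}\label{e:nw}
d(S^3_f(K),\spinc_s)=\frac{(f-2s)^2}{4f}-\frac14-2V_s(K),\qquad 0\le s\le f/2.
\end{equation}
Connected sums and mirror images correspond to tensor products and duals of complexes~\cite{OS04}.

The complex of a positive torus knot $T$ is a \emph{staircase}~\cite{OS05}. Its degree zero generators form a sequence along which one filtration increases and the other decreases. The sum of two consecutive ones is the boundary of a degree one generator, whose level is the coordinatewise maximum of their levels. If $T$ has genus $g$ and semigroup $\Gamma$, then~\cite{BL}
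\begin{equation}\label{e:semi}
V_s(T)=\bigl|\Gamma\cap[0,g-s)\bigr|.
\end{equation}
For $T_{2,2m+1}$ the degree zero generators are $x_0,\dots,x_m$, with $x_a$ at level $(a,m-a)$. Finally, $CFK^\infty(mD)$ is filtered homotopy equivalent to the direct sum of $CFK^\infty(T_{2,2m+1})$ and an acyclic complex~\cite[Proposition 6.1 and Theorem B.1]{HKL}.

\section{Computing the effect of infection on $d$}\label{s:inf}

Let $\eta_1\cup\dots\cup\eta_m$ be a framed oriented link, with exterior $X$, in a $\Z/2$--homology sphere $Y$. Call the link \emph{isotropic} if each longitude is rationally null-homologous in $X$. For a tuple of knots $\bJ=(J_1,\dots,J_m)$, let $Y(\bJ)$ be the result of infecting along each $\eta_i$ by $J_i$. Characters on $Y$ and on $Y(\bJ)$ both correspond to characters on $X$ that kill the meridians. Given such a character $\chi$, put
$$\delta(\bJ)=d(Y(\bJ),\chi)-d(Y,\chi).$$
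We show that, up to a controlled error, $\delta$ is additive and depends only on the values $\chi(\eta_i)$.

\subsection{Comparing two links}

\begin{lemma}\label{l:compare}
Let $(Y,\{\eta_i\},\chi)$ and $(Y',\{\eta_i'\},\chi')$ be isotropic $m$--component links with characters, and suppose that $\chi(\eta_i)=\chi'(\eta'_i)$ for all $i$. Form $Q=X\cup-X'$ by matching meridians and longitudes. Let $G\subset Q$ be a compact $3$--dimensional submanifold such that every nonzero combination of the meridians has nonzero intersection with some class in $H_2(G;\Q)$. Then for all $\bJ$,
$$|\delta(\bJ)-\delta'(\bJ)|\le\kappa(\partial(G\times[0,1])).$$
\end{lemma}

\begin{proof}
Let $E=\bigsqcup E_{J_i}$. Glue $Y(\bJ)\times[0,1]$ to $-Y'(\bJ)\times[0,1]$ along $E\times1$. This gives a cobordism $Z_\bJ$ from $Y(\bJ)\sqcup-Y'(\bJ)$ to $Q$, homotopy equivalent to $Q\cup_{\partial E}E$. Let $Z_0$ be the same cobordism for the tuple of unknots, and put $Z=Z_\bJ\cup_Q-Z_0$.

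The characters agree on the gluing tori, so they extend over $Z$. The torsion of $H_1(Y-\eta_i)$ has odd order, so an odd multiple of the longitude of $\eta_i$ bounds an oriented surface in the exterior of $\eta_i$. Hence the spin structure of $Y$ induces on each torus the structure for which both meridian and longitude bound. The same is true for $Y'$ and for knot exteriors in $S^3$. Thus $Z$ is spin.

Now use rational coefficients. The group $H_2(Z_\bJ,Q)=H_2(E,\partial E)$ has a basis of Seifert surfaces, whose boundaries are the meridians of the $\eta_i$. These meridians are independent in $H_1(Q)$ by hypothesis. So $H_2(Q)\to H_2(Z_\bJ)$ is onto, and the meridians span the kernel of $H_1(Q)\to H_1(Z_\bJ)$. The same holds for $Z_0$.

Suppose that a class in $H_2(Z)$ is represented away from $G$. Its Mayer--Vietoris boundary is a combination of meridians that pairs trivially with $H_2(G)$, and is therefore zero. The class then comes from $H_2(Q)$, and any two such classes have intersection number zero. Thus removing $G\times[0,1]$ from a bicollar of $Q$ leaves a manifold with zero intersection form. Apply Lemma~\ref{l:zero}.
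\end{proof}

\subsection{A model computation}\label{ss:model}
Let $p$ be an odd prime. Let $L_1$ be the closure of the braid $\sigma_1\cdots\sigma_{p-1}$, let $L_2$ be its axis, and let $\mu_1,\mu_2$ be their meridians. Let $Y_p$ be the result of $0$--surgery on both components. The linking matrix is $\left(\begin{smallmatrix}0&p\\p&0\end{smallmatrix}\right)$, so $H_1(Y_p)=(\Z/p)^2$, and each $\mu_i$ with its $0$--framing is an isotropic knot. Infection along $\mu_1$ by $J$ ties $J$ into $L_1$. Call the result $Y_p(J)$.

\begin{lemma}\label{l:model}
Suppose that $\chi(\mu_1)=j/p$ with $0<j<p/2$, and $\chi(\mu_2)=0$. Then for all $m\geq1$,
$$d(Y_p(-mD),\chi)\ge 2jm/p-2j.$$
\end{lemma}

\begin{proof}
Choose an even integer $n\ge2m$ and attach a $2$--handle along $\mu_2$ with framing $n$. This cobordism is positive definite, and $\chi$ extends over it. It is spin, since all three framings are even. At the upper end the coefficient of $L_2$ has become $-1/n$, so that end is
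$$S^3_f(K),\qquad f=p^2n,\quad K=T\cs-mD,\quad T=T_{p,pn+1}.$$
The spin structure bounds on $\mu_1$, so it extends over the trace of the surgery on $K$ and has label $f/2$. Twisting by $\chi$ changes the label by $\pm jf/p$. Up to conjugation we obtain $\spinc_s$ with $s=f/2-jpn$. By~\eqref{e:bg} and~\eqref{e:nw},
\begin{equation}\label{e:lower}
d(Y_p(-mD),\chi)\ge d(S^3_f(K),\spinc_s)+\tfrac14=j^2n-2V_s(K).
\end{equation}

We claim that $V_s(K)\le v$, where
$$v=\max_{0\le a\le m}\bigl(V_{s+m-2a}(T)-a\bigr).$$
By the definition of $v$, for each $a$ there is a degree zero generator of the staircase of $T$ at level at most $(a,m-a)+(v,s+v)$. Send $x_a$ to it. Send the generator with boundary $x_{a-1}+x_a$ to the sum of the degree one generators lying between the two images. This defines a chain map $CFK^\infty(T_{2,2m+1})\to CFK^\infty(T)$ that is an isomorphism on homology and raises filtration by at most $(v,s+v)$. Equivalently, it is a generating cycle of $CFK^\infty(T)\otimes CFK^\infty(T_{2,2m+1})^*$ at level at most $(v,s+v)$. The claim follows.

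The genus of $T$ is $g=(p-1)pn/2$, so $g-s=(j-\frac12)pn$. The elements of $\Gamma$ are the numbers $i(pn+1)+pi'$ with $0\le i<p$ and $i'\ge0$. If $|b|\le m$, those less than $g-s-b$ all have $i<j$. So~\eqref{e:semi} gives
$$V_{s+b}(T)\le\sum_{i=0}^{j-1}\Bigl((j-\tfrac12-i)n-\frac bp+1\Bigr)=\frac{j^2n}2-\frac{jb}p+j.$$
Taking $b=m-2a$ and using $2j<p$, we get $v\le j^2n/2-jm/p+j$. Substitute this in~\eqref{e:lower}.
\end{proof}

\subsection{The general estimate}
A \emph{carrier} for a link with exterior $X$ is a compact $3$--dimensional submanifold $\Omega\subset X$ with two properties. It meets $\partial X$ in disjoint longitudinal annuli, and every longitude is in the image of
$$H_2(\Omega,\Omega\cap\partial X;\Q)\to H_1(\partial X;\Q).$$
A link with a carrier is isotropic. Let $\widehat\Omega$ be the double of $\Omega$ along the annuli, and put $\kappa_\Omega=\kappa(\partial(\widehat\Omega\times[0,1]))$. This number is additive over the components of $\Omega$. For $x\in\Q/\Z$, let $\|x\|$ be the distance from $x$ to $0$.

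\begin{theorem}\label{t:estimate}
Let $p$ be an odd prime. There are real numbers $h_x(J)$, defined for $x\in\frac1p\Z/\Z$ and knots $J$, with
$$h_0(J)=0,\qquad h_x(-D)\ge2\|x\|,$$
and with the following property. For any link with a carrier $\Omega$, any character with all $\chi(\eta_i)\in\frac1p\Z/\Z$, any $\bJ$ and any $k\geq0$,
$$\Bigl|\delta(k\bJ)-k\sum_ih_{\chi(\eta_i)}(J_i)\Bigr|\le\kappa_\Omega.$$
\end{theorem}

\begin{proof}
Choose longitudinal push-offs of the $\eta_i$ that miss $\Omega$. Infect along them by a tuple $\bJ'$ to obtain $Y'$, which still contains the link and its carrier. Then $Y'\cong Y(\bJ')$ and $Y'(\bJ)\cong Y(\bJ\cs\bJ')$. Doubling the relative classes in $\Omega$ gives classes in $\widehat\Omega\subset Q$ dual to the meridians. So Lemma~\ref{l:compare} with $G=\widehat\Omega$ yields
$$|\delta(\bJ\cs\bJ')-\delta(\bJ)-\delta(\bJ')|\le\kappa_\Omega .$$
Thus $\delta$ is a quasimorphism on the commutative monoid of tuples of knots. Consequently $h(\bJ)=\lim_{k\to\infty}\delta(k\bJ)/k$ exists, is additive, and satisfies $|\delta-h|\le\kappa_\Omega$.

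By additivity, $h(\bJ)$ is the sum of the corresponding limits for the single knots $\eta_i$. For any two isotropic knots with the same character value, Lemma~\ref{l:compare} applies with $G=Q$ and gives a bound independent of the companion. So each of these limits depends only on $x=\chi(\eta_i)$ and $J_i$. Call it $h_x(J_i)$. The unknot in $S^3$ shows that $h_0=0$. Lemma~\ref{l:model}, with the symmetry $\chi\mapsto-\chi$, shows that $h_x(-D)\ge2\|x\|$.
\end{proof}

\section{Branched covers of large degree}\label{s:covers}

Fix an odd prime $p$. In this section $N$ ranges over sufficiently large primes, and $O(1)$ denotes a quantity bounded independently of $N$.

Let $E$ be the exterior of a knot or concordance, and let $\F$ be $\F_2$ or $\F_p$. The reduced homology of $\wE$ with coefficients in $\F$ is finite, and $t-1$ acts invertibly on it~\cite{Mil}. So does $t^N-1$, once $N$ is prime to the order of $t$. By the Wang sequence, the $N$--fold branched cover then has the $\F$--homology of $S^3$. Moreover, any given compact subset of $\wE$ embeds in that cover for large $N$. We write $\Sigma_N(K)$ for the branched cover of a knot $K$.

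\subsection{Creating torsion}
Let $X_p$ be the exterior of $\mu_1\subset Y_p$, and let $l\subset\partial X_p$ be the longitude. Then $H_1(X_p)=\Z\oplus\Z/p$, and $pl$ generates the kernel of $H_1(\partial X_p)\to H_1(X_p)$. Over $\Q$ and $\F_2$, the manifold $X_p$ has the homology of a solid torus with meridian $l$.

Let $\gamma$ be an oriented knot in $\wE_K$. Fix a way of replacing its tubular neighborhood by $X_p$ that identifies its meridian with $l$. Making this replacement in $\Sigma_N(K)$ gives a $\Z/2$--homology sphere $\Sigma_N(K,\gamma)$. The mod $p$ linking number with $\gamma$, divided by $p$, is a character on the exterior of $\gamma$ in $\Sigma_N(K)$. It kills $pl$, so it extends over $X_p$ because $\Q/\Z$ is divisible. Choose any extension $\chi_\gamma$ and define
$$\theta_N(K,\gamma)=d(\Sigma_N(K,\gamma),\chi_\gamma)-d(\Sigma_N(K),0).$$
By additivity of $d$, for any knot $J$ we have
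\begin{equation}\label{e:stable}
\theta_N(J\cs K,\gamma)=\theta_N(K,\gamma).
\end{equation}

\begin{prop}\label{p:transfer}
Let $C$ be a concordance from $K$ to $K'$. If $\gamma\subset\wE_K$ and $\gamma'\subset\wE_{K'}$ have the same class in $H_1(\wE_C;\F_p)$, then
$$\theta_N(K,\gamma)-\theta_N(K',\gamma')=O(1).$$
\end{prop}

\begin{proof}
Remove an open collar of the boundary of $\wE_C$, and push the two curves across the collar along product annuli. In the remainder, choose a compact $4$--dimensional submanifold $G$ containing neighborhoods of the pushed curves and a mod $p$ homology between them. The union of $G$ and the annuli embeds in the branched cover $W_N$ of $C$. It supports a relative mod $p$ cycle with boundary $\gamma'-\gamma$.

Since $H^1(W_N;\F_p)=H^2(W_N;\F_p)=0$, linking with this cycle defines a character on the complement of $G$ and the annuli. It takes the value $1/p$ on the meridians of $\gamma$ and $\gamma'$, so it restricts to the linking characters at the two ends.

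Delete the interior of $G$ from $W_N$, and replace a neighborhood of each annulus by $X_p\times[0,1]$. The resulting manifold $Z$ has boundary
$$-\Sigma_N(K,\gamma)\sqcup\Sigma_N(K',\gamma')\sqcup M.$$
Here $M$ is obtained from $\partial G$ by replacing two solid tori, and it does not depend on $N$. The character extends over $Z$, restricting to $\chi_\gamma$ and $\chi_{\gamma'}$. The spin structure of $W_N$ extends too, since $X_p$ is a $\Z/2$--homology solid torus with the same meridian.

A rational $2$--cycle in $Z$ can be arranged to meet each $X_p\times[0,1]$ in a single level, in a chain bounded by a multiple of $l$. For two cycles we may use different levels. Replacing these chains by meridian disks gives cycles in $W_N$ with the same intersection number. That number is zero, because $H_2(W_N;\Q)=0$.

Lemma~\ref{l:zero} now bounds the difference of the first terms of $\theta_N$ by $\kappa(M)$. Applied to $W_N$, it shows that the second terms are equal.
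\end{proof}

\subsection{Computing $\theta_N(P_k,\gamma)$}
Fix one of the two types. Wherever $F$ or $\tau F$ crosses a curve used to construct $P_0$, replace a meridian disk of that curve by a Seifert surface of the companion, using disjoint parallel copies. This gives disjoint surfaces $F^+$ and $F^-$ in the exterior of $P_0\cup\eta\cup\tau\eta$. They lift to $\wE_{P_0}$ and still satisfy~\eqref{e:bdry}, with respect to the lifts $\eta_i$ of $\eta$ and $\eta_i'$ of $\tau\eta$ respectively.

In $\Sigma_N(P_0)$ the equations~\eqref{e:bdry} are indexed by $\Z/N$. Their matrix presents the summand $\Lambda/(q,t^N-1)$ of $H_1(\Sigma_N(P_0))$, so it is invertible over $\Q$ and over $\F_p$. Therefore product neighborhoods of the $2N$ lifted surfaces form a carrier $\Omega$ for the link $\bigcup_i(\eta_i\cup\eta'_i)$. We have
$$\kappa_\Omega=c_0N,$$
where $c_0$ depends only on the surfaces $F^\pm$. It is essential that $c_0$ is independent of $p$.

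Represent each class of $B/pB$ by a knot $\gamma$ that lies over the ball containing $R_0$, misses all the infection tori, and is transverse to the lifted surfaces. We use $\gamma_0$ to represent its own class. These finitely many knots lie in $\wE_{P_k}$ for every $k$. Let $\Theta_N(k)$ be the average of $\theta_N(P_k,\gamma)$ over them, using corresponding characters for all $k$.

\begin{prop}\label{p:growth}
If $p\nmid q_0$ and $k>k'$, then
$$\Theta_N(k)-\Theta_N(k')\ge\Bigl(\frac{4(k-k')}{9e}-4c_0\Bigr)N-O(1).$$
\end{prop}

\begin{proof}
Remove a neighborhood of $\gamma$ from $\Omega$ and add $X_p$. The result $\Omega_\gamma$ is a carrier for the same link in $\Sigma_N(P_0,\gamma)$, because the new boundary circles of the surfaces bound rationally in $X_p$. The component containing $X_p$ is independent of $N$, and the other components are components of $\Omega$. Hence $\kappa_{\Omega_\gamma}\le c_0N+O(1)$.

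The curve $\gamma$ misses the lifts of $F^-$, so~\eqref{e:bdry} gives $\chi_\gamma(\eta_i')=0$ for all $i$. Apply Theorem~\ref{t:estimate} to $(\Sigma_N(P_0,\gamma),\chi_\gamma)$ and to $(\Sigma_N(P_0),0)$, for both $k$ and $k'$. This gives
\begin{equation}\label{e:diff}
\theta_N(P_k,\gamma)-\theta_N(P_{k'},\gamma)\ge2(k-k')\sum_{i\in\Z/N}\|\chi_\gamma(\eta_i)\|-4c_0N-O(1).
\end{equation}

The numbers $x_i=\chi_{\gamma_0}(\eta_i)$ satisfy
$$\sum_{a=0}^eq_ax_{i+a}=0\quad(0<i<N),\qquad \sum_{a=0}^eq_ax_{a}=\pm1/p.$$
Suppose that $e$ cyclically consecutive $x_i$ vanish. Since $q_0=q_e$ is a unit mod $p$, the first set of equations then forces all the $x_i$ to vanish, contradicting the last equation. So at least $N/e$ of the $x_i$ are nonzero.

The additive relations among the classes of the curves $\gamma$ are realized by finitely many mod $p$ chains in $\wE_{P_0}$. All but $O(1)$ of the $\eta_i$ miss these chains. For those $i$, the function $\gamma\mapsto\chi_\gamma(\eta_i)$ is a homomorphism $B/pB\to\frac1p\Z/\Z$. It is surjective for at least $N/e-O(1)$ values of $i$. For each such $i$ the average of $\|\chi_\gamma(\eta_i)\|$ is $(p^2-1)/4p^2\ge2/9$. Averaging~\eqref{e:diff} completes the proof.
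\end{proof}

\begin{theorem}\label{t:distinct}
If $k-k'>9ec_0$, then $\ell(P_k-P_{k'})\ne0$.
\end{theorem}

\begin{proof}
Suppose that the length is zero, and take $J$, $C$ and $\psi$ from Lemma~\ref{l:psi}. Then $\rho\circ\psi=\rho$, so $\psi$ preserves $A(R_0)=B\otimes\Q$ by Proposition~\ref{p:rigid}. The module $B$ is finitely generated over $\Lambda$ and has no $\Z$--torsion. Hence, for all but finitely many $p$, the map $\psi$ restricts to an automorphism of $B\otimes\Z_{(p)}$, and $x$ and $\psi x$ have the same image in $H_1(\wE_C;\Z_{(p)})$ for every $x\in B$.

Choose such an odd $p$ not dividing $q_0$. Then $\psi$ permutes $B/pB$, and corresponding classes agree in $H_1(\wE_C;\F_p)$. Proposition~\ref{p:transfer} and~\eqref{e:stable} give $\Theta_N(k)-\Theta_N(k')=O(1)$. This contradicts Proposition~\ref{p:growth} as $N\to\infty$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{main}}]
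Choose an integer $a$ exceeding $9ec_0$ for each type in use. Let $\mathcal P$ consist of the knots $P_{ia}$, $i\ge0$, of those types. By Proposition~\ref{p:rigid}, Lemma~\ref{l:order} and Theorem~\ref{t:distinct}, Corollary~\ref{c:family} applies to $\mathcal P$.

For each type and $i\ge1$ put $K_i=P_{ia}\cs-P_0$. This knot is topologically slice and has Alexander polynomial $q^8$. The homomorphism $\varphi_{P_{ia}}$ takes the value $1$ on $K_i$ and vanishes on all the other knots just defined, of either type. In type I it takes values in $\Z$. In type II it takes values in $\Z/2$, and $2K_i=0$. So these knots generate a group $\calg_S$ as in (2). The formula
$$r_S(g)=\sum\varphi_{P_{ia}}(g)\,K_i,$$
summed over the types and over $i\geq1$, has finitely many nonzero terms and defines a retraction onto $\calg_S$. Property (1) follows from Theorem~\ref{t:hom}.
\end{proof}

\section{Primary decompositions}\label{s:primary}

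\begin{proof}[{\bf Proof of Theorem~\ref{primary}}]
For $S=\{\lambda\}$, we have $\calg_S\subset\calt_\lambda$, and $r_S$ vanishes on $\calt^\lambda$. The composite
$$\calg_S\to\calt_\lambda/\calc_\Delta\to\calc_T/\calt^\lambda\to\calg_S$$
is the identity, which proves (1).

For (2), choose $\mu=(m+1)t-m$, with $m\geq1$, not associate to $\lambda$ or $\lambda^*$. Then $\mu(t^2)$ is irreducible, since $m(m+1)$ is not a square. Let $S=\{\lambda,\mu\}$, so that $\calg_S\cong\Z^\infty\oplus(\Z/2)^\infty$. The retraction $r_S$ vanishes on both $\calt^\lambda$ and $\calt^\mu$, and every $\calt_\nu$ lies in one of these two subgroups. Hence $\calg_S$ splits off $\calc_T/\calt^\lambda$, off $\calc_T/(\calt^\lambda+\calt_\lambda)$, and off the cokernel of $\Phi_L$.

Finally, the homomorphism
$$\bigoplus_\nu\calc_T/\calt^\nu\to\calg_S,\qquad(g_\nu)\mapsto r_S(g_\lambda)-r_S(g_\mu),$$
vanishes on the image of $\Phi_R$. It is split by mapping $\calg_S$ into the $\lambda$ coordinate.
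\end{proof}

Every $\varphi_P$ vanishes on the kernel of $\Phi_R$, by the last statement of Theorem~\ref{t:hom}. So these homomorphisms cannot detect a failure of injectivity.

\section{Algebraically slice knots}\label{s:top}

Livingston~\cite{Liv03} used Floer homology to split a copy of $\Z$ off the smooth concordance group of algebraically slice knots. Facts ($\rho$1)--($\rho$4) hold for locally flat concordances, so Sections~\ref{s:met}--\ref{s:knots} apply equally to the topological concordance group $\calc^{top}$.

\begin{theorem}
The group $\calc^{top}$ has a direct summand $\Z^\infty\oplus(\Z/2)^\infty$ consisting of algebraically slice knots.
\end{theorem}

\begin{proof}
For each $m\geq1$, take the knots $P_0$ of both types for $S=\{(m+1)t-m\}$. Each has the Blanchfield form of the slice knot $R$, and so is algebraically slice. Different values of $m$ give nonisomorphic modules. By Lemmas~\ref{l:psi} and~\ref{l:order}, this family satisfies the topological version of Corollary~\ref{c:family}. The map $g\mapsto\sum_P\varphi_P(g)P$ is the required retraction.
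\end{proof}

\appendix
\section{Rigidity of the knots $P_k$}

Here we prove Proposition~\ref{p:rigid}, using two observations.

\vskip.05in
\noindent(a) \emph{If a signed sum of at most four values of $\rho$ vanishes, then the same signed sum of values of $\epsilon_j$ vanishes for every $j$.} The latter sums are integers $a_j$ with $|a_j|\le4$. If they are not all zero, then $|\sum_j10^ja_j|>5$. In~\eqref{e:rho} this contributes more than $5c$, while $\rho_R$ contributes at most $4c$.

\vskip.05in
\noindent(b) \emph{Given nonzero homogeneous polynomial maps from $A$ to rational vector spaces, of positive degrees summing to at most four, there is a $z_j$ at which none vanishes.} Indeed, take the product of one nonzero coordinate of each map. This polynomial has degree at most four, so it cannot vanish on the whole grid $\{0,\dots,4\}^{\dim A}$. It does vanish at the origin.

\subsection{Type I}
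Since $\rho(u)>\rho(0)$ for $u\ne0$, condition (R1) holds with $x=0$. Given nonzero $u$ and $v$, use (b) to find $j$ with $\Bl(u,z_j)\ne0$ and $\Bl(v,z_j)\ne0$. Then $\partial_u\partial_v\epsilon_j(0)=\epsilon_j(u+v)-2\ne0$, and (a) gives (R2).

\subsection{Type II}
Choose $\lambda\in S$ with $\lambda(t^2)$ irreducible. Then $t$ is not a square in either of the fields $\Lambda_\Q/\lambda$ and $\Lambda_\Q/\lambda^*$. Call a submodule of $A$ a \emph{plane} if it is a two-dimensional vector space over one of these fields.

\begin{lemma}\label{l:plane}
Given nonzero $u,v\in A$ and a plane $\Pi$, there are an index $j$ and an element $x\in\Pi$ with
$$\Bl(u,z_j)\ne0,\quad\Bl(v,z_j)\ne0,\quad\Bl(x,z_j)=0,\quad\Bl(x,\tau z_j)\ne0.$$
\end{lemma}

\begin{proof}
Let $\Bbbk$ be the field in question, let $A'\cong\Bbbk^4$ be the primary summand of $A$ containing $\Pi$, and let $w_1,w_2$ be a basis of $\Pi$. For $z\in A$, regard $f_z=\Bl(\,\cdot\,,z)$ as a $\Bbbk$--linear functional on $A'$. Every functional arises in this way. By~\eqref{e:tau}, $f_{\tau z}=-f_z\circ\tau^{-1}$. So $f_z$ and $f_{\tau z}$ are independent on $\Pi$ exactly when
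$$f_z(w_1)f_z(\tau^{-1}w_2)-f_z(w_2)f_z(\tau^{-1}w_1)\ne0.$$
The left side is a quadratic function of $z$ over $\Q$. If it vanished identically, then $w_1\cdot\tau^{-1}w_2=w_2\cdot\tau^{-1}w_1$ in the symmetric algebra of $A'$ over $\Bbbk$. Unique factorization would make $w_1$ an eigenvector of $\tau$. This is impossible, since $\tau^2=t$ and $t$ is not a square in $\Bbbk$.

By (b), some $z_j$ satisfies the first two conditions and makes $f_{z_j}$ and $f_{\tau z_j}$ independent on $\Pi$. The existence of $x$ follows.
\end{proof}

Replace $x$ by a large integer multiple, so that $x+u$, $x+v$ and $x+u+v$ also pair nontrivially with $\tau z_j$. Then
$$\partial_u\epsilon_j(x)=1,\qquad\partial_u\partial_v\epsilon_j(x)=[\Bl(u+v,z_j)\ne0]-2\ne0.$$
By (a), the second formula gives (R2).

The first formula gives (R1), provided that $I^\perp$ contains a plane whenever $I$ is isotropic. By duality, the rank of the $\lambda$--primary part of $I^\perp$ and the rank of the $\lambda^*$--primary part of $I$ add up to four. One of them is therefore at least two. Since $I\subset I^\perp$, the required plane exists.

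\subsection{Isometries}
Suppose that $\rho\circ\psi=\rho$. By (a), $\epsilon_j\circ\psi=\epsilon_j$ for all $j$. Let $z_j$ be one of the basis elements lying in $B$, and put $H_j=\{x:\Bl(x,z_j)=0\}$.

In type I, $H_j$ is the zero set of $\epsilon_j$. In type II, $H_j$ contains $A(-R_0)$, which pairs nontrivially with $\tau z_j$. So the set $\{\epsilon_j=-1\}$ is the complement of a proper subspace in $H_j$, and it spans $H_j$.

In either case $\psi$ preserves each such $H_j$, and hence their intersection $A(R_0)^\perp$. Being an isometry, it preserves $A(R_0)$. This completes the proof of Proposition~\ref{p:rigid}.\qed

\begin{thebibliography}{99}

\bibitem{BG} S.~Behrens and M.~Golla, \emph{Heegaard Floer correction terms, with a twist}, Quantum Topol. 9 (2018); arXiv:1505.07401.

\bibitem{BL} M.~Borodzik and C.~Livingston, \emph{Heegaard Floer homology and rational cuspidal curves}, Forum Math. Sigma 2 (2014).

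\bibitem{Cha} J.~C.~Cha, \emph{Primary decomposition in the smooth concordance group of topologically slice knots}, Forum Math. Sigma 9 (2021); arXiv:1910.14629.

\bibitem{CK} J.~C.~Cha and M.~H.~Kim, \emph{The bipolar filtration of topologically slice knots}, Adv. Math. 388 (2021).

\bibitem{ChG} J.~Cheeger and M.~Gromov, \emph{Bounds on the von Neumann dimension of $L^2$-cohomology and the Gauss--Bonnet theorem for open manifolds}, J. Differential Geom. 21 (1985).

\bibitem{CHH} T.~Cochran, S.~Harvey and P.~Horn, \emph{Filtering smooth concordance classes of topologically slice knots}, Geom. Topol. 17 (2013).

\bibitem{CHL1} T.~Cochran, S.~Harvey and C.~Leidy, \emph{Knot concordance and higher-order Blanchfield duality}, Geom. Topol. 13 (2009).

\bibitem{CHL2} T.~Cochran, S.~Harvey and C.~Leidy, \emph{$2$-torsion in the $n$-solvable filtration of the knot concordance group}, Proc. London Math. Soc. 102 (2011).

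\bibitem{COT1} T.~Cochran, K.~Orr and P.~Teichner, \emph{Knot concordance, Whitney towers and $L^2$-signatures}, Ann. of Math. 157 (2003).

\bibitem{COT2} T.~Cochran, K.~Orr and P.~Teichner, \emph{Structure in the classical knot concordance group}, Comment. Math. Helv. 79 (2004).

\bibitem{CT} T.~Cochran and P.~Teichner, \emph{Knot concordance and von Neumann $\rho$-invariants}, Duke Math. J. 137 (2007).

\bibitem{DHST} I.~Dai, J.~Hom, M.~Stoffregen and L.~Truong, \emph{More concordance homomorphisms from knot Floer homology}, Geom. Topol. 25 (2021).

\bibitem{Dav} C.~W.~Davis, \emph{Von Neumann rho invariants and torsion in the topological knot concordance group}, arXiv:1010.5020.

\bibitem{Don} S.~Donaldson, \emph{An application of gauge theory to four-dimensional topology}, J. Differential Geom. 18 (1983).

\bibitem{FQ} M.~Freedman and F.~Quinn, \emph{Topology of $4$-manifolds}, Princeton University Press, 1990.

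\bibitem{HKL} M.~Hedden, S.-G.~Kim and C.~Livingston, \emph{Topologically slice knots of smooth concordance order two}, J. Differential Geom. 102 (2016), 353--393.

\bibitem{HLR} M.~Hedden, C.~Livingston and D.~Ruberman, \emph{Topologically slice knots with nontrivial Alexander polynomial}, Adv. Math. 231 (2012), 913--939.

\bibitem{HHL} K.~Hendricks, J.~Hom and T.~Lidman, \emph{Applications of involutive Heegaard Floer homology}, J. Inst. Math. Jussieu 20 (2021).

\bibitem{Hom} J.~Hom, \emph{An infinite-rank summand of topologically slice knots}, Geom. Topol. 19 (2015), 1063--1110; see the corrigendum, arXiv:1310.4476v2.

\bibitem{KKK} M.~H.~Kim, S.-G.~Kim and T.~Kim, \emph{One-bipolar topologically slice knots and primary decomposition}, arXiv:1911.08055.

\bibitem{KP} M.~H.~Kim and K.~Park, \emph{An infinite-rank summand of knots with trivial Alexander polynomial}, arXiv:1604.04037.

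\bibitem{KK} S.-G.~Kim and T.~Kim, \emph{Polynomial splittings of metabelian von Neumann rho-invariants of knots}, arXiv:0710.1929.

\bibitem{TK} T.~Kim, \emph{Knots having the same Seifert form and primary decomposition of knot concordance}, arXiv:1708.05962.

\bibitem{Lev} J.~Levine, \emph{A characterization of knot polynomials}, Topology 4 (1965).

\bibitem{Liv02} C.~Livingston, \emph{Seifert forms and concordance}, Geom. Topol. 6 (2002).

\bibitem{Liv03} C.~Livingston, \emph{Splitting the concordance group of algebraically slice knots}, Geom. Topol. 7 (2003), 641--643.

\bibitem{Liv21} C.~Livingston, \emph{Primary decompositions of knot concordance}, New York J. Math. 27 (2021), 776--786.

\bibitem{Mil} J.~Milnor, \emph{Infinite cyclic coverings}, Conference on the Topology of Manifolds, Prindle, Weber \& Schmidt, 1968.

\bibitem{NW} Y.~Ni and Z.~Wu, \emph{Cosmetic surgeries on knots in $S^3$}, J. Reine Angew. Math. 706 (2015).

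\bibitem{OSS} P.~Ozsv\'ath, A.~Stipsicz and Z.~Szab\'o, \emph{Concordance homomorphisms from knot Floer homology}, Adv. Math. 315 (2017).

\bibitem{OS03} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Absolutely graded Floer homologies and intersection forms for four-manifolds with boundary}, Adv. Math. 173 (2003), 179--261.

\bibitem{OS04} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Holomorphic disks and knot invariants}, Adv. Math. 186 (2004), 58--116.

\bibitem{OS05} P.~Ozsv\'ath and Z.~Szab\'o, \emph{On knot Floer homology and lens space surgeries}, Topology 44 (2005).

\bibitem{SY} K.~Sato and A.~Yasuhara, \emph{Structure and unique factorization in concordance groups of links}, arXiv:2604.06514.

\end{thebibliography}

\end{document}
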